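\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\LOG}{LOG}
\DeclareMathOperator{\re}{Re}

\title{Lehmer's problem in quadratic mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $L^2$ form of Lehmer's conjecture. If a nonzero algebraic integer of degree $d$ is not a root of unity, then the quadratic mean of $\log^+|\cdot|$ over its conjugates exceeds $1/(7d)$. Moreover $d$ may be replaced by the degree over the maximal abelian extension of $\Q$. The $L^\infty$ form is the Schinzel--Zassenhaus conjecture, proved by Dimitrov, and the $L^1$ form is Lehmer's conjecture itself. It follows that nonzero vectors in the unit lattice of a number field of degree $n$ have Euclidean length at least $1/(5\sqrt n)$, which is the optimal order.

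The main new ingredient is an Archimedean local inequality. It bounds the capacity of a union of radial segments in terms of the sum of the squares of their logarithmic lengths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Kronecker's theorem, a nonzero algebraic integer which is not a root of unity has a conjugate outside the closed unit disc. This paper determines, up to a constant factor, how far outside the conjugates must lie in the mean square sense.

\subsection{The quadratic Lehmer inequality}

Let $\alpha\neq0$ be an algebraic integer of degree $d$, not a root of unity, with complex conjugates $\alpha_1,\dots,\alpha_d$. With $\log^+t\coloneqq\max(\log t,0)$, set
\begin{equation}
h_p(\alpha)\coloneqq\Bigl(\frac1d\sum_{i=1}^d(\log^+|\alpha_i|)^p\Bigr)^{1/p}\quad(1\le p<\infty),
\qquad
h_\infty(\alpha)\coloneqq\max_i\log^+|\alpha_i|.
\end{equation}
These means are nondecreasing in $p$. The number $h_1(\alpha)$ is the Weil height, and $M(\alpha)\coloneqq e^{dh_1(\alpha)}$ is the Mahler measure. For each $p$, one can ask whether
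\begin{equation}\label{eq:Lp}
h_p(\alpha)\overset{?}{\ge}\frac{c(p)}{d}
\end{equation}
for a constant $c(p)>0$. The numbers $2^{1/d}$ show that no better dependence on $d$ is possible.

The case $p=1$ is Lehmer's problem \cite{Lehmer}. Dobrowolski \cite{Dob} proved
\begin{equation}\label{eq:Dob}
h_1(\alpha)\gg\frac1d\Bigl(\frac{\log\log 3d}{\log 3d}\Bigr)^3 .
\end{equation}
Amoroso and Zannier \cite{AZ} proved a bound of the same shape, with a larger power of the logarithm, in terms of the \emph{relative degree}
\[
D(\alpha)\coloneqq[\Q^{\ab}(\alpha):\Q^{\ab}]\le d .
\]
The case $p=\infty$ is the conjecture of Schinzel and Zassenhaus \cite{SZ}. Dimitrov \cite{Dim} proved it with $c(\infty)=(\log2)/4$, and also proved a relative version over $\Q^{\ab}$.

As far as we know, \eqref{eq:Lp} was open for every finite $p$. Dimitrov's bound may be realized by a single conjugate, so its statement only gives $h_p(\alpha)\gg d^{-1-1/p}$. This is weaker than \eqref{eq:Dob}. We prove \eqref{eq:Lp} for all $p\ge2$, in the relative form. Throughout the paper, we put
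\begin{equation}\label{eq:constants}
\kappa\coloneqq\frac{7\zeta(3)}{\pi^2}=0.8525\ldots,\qquad c_0\coloneqq\frac{\kappa}{40}=0.02131\ldots
\end{equation}

\begin{theorem}\label{thm:intro}
Let $\alpha$ be a nonzero algebraic integer which is not a root of unity. Then
\begin{equation}
h_2(\alpha)^2\ge\frac{c_0}{D(\alpha)^2}.
\end{equation}
In particular $h_2(\alpha)>1/(7D(\alpha))\ge1/(7d)$.
\end{theorem}

The range $1\le p<2$, which includes Lehmer's original problem, is not settled here (see Remark \ref{rem:p<2}). We do obtain Lehmer's conjecture for algebraic integers whose conjugates all have modulus at most $1+O(1/d)$, by Corollary \ref{cor:Mahler} below.

\subsection{Euclidean lengths of units}

The exponent $p=2$ is the one which governs the Euclidean geometry of units. Let $L$ be a number field of degree $n$. Given $\varepsilon\in\OO_L^\times$, set
\[
\LOG(\varepsilon)\coloneqq(e_v\log|\varepsilon|_v)_{v\mid\infty},
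\]
where $e_v=1$ at real places and $e_v=2$ at complex places, and $|\cdot|_v$ extends the usual absolute value on $\Q$. Let $\lambda(L)$ be the least Euclidean length of a nonzero vector of the lattice $\LOG(\OO_L^\times)$.

Siegel \cite{Siegel} showed that $\lambda(L)$ can be as small as $O(n^{-1/2}\log n)$; see \cite[\S1]{CFS}. In the other direction, Dobrowolski's bound gives
\[
\lambda(L)\gg n^{-1/2}(\log\log 3n/\log 3n)^3,
\]
as in Kessler \cite{Kessler}. Theorem \ref{thm:intro} determines the correct order.

\begin{corollary}\label{cor:lattice}
Every number field $L$ of degree $n$ with infinite unit group satisfies
\[
\lambda(L)>\frac1{5\sqrt n}.
\]
For each even $n\ge2$, there is a field of degree $n$ with $\lambda(L)<7/(5\sqrt n)$.
\end{corollary}

Bertrand \cite{Ber} asked whether the sublattices of $\LOG(\OO_L^\times)$ of a given rank $j\ge2$ have covolume bounded below independently of $L$. Amoroso and David \cite{AD} proved this for $j\ge3$; see also \cite{AD21} and \cite[\S2]{AV}. Corollary \ref{cor:lattice} is the sharp substitute for $j=1$.

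A positive answer in the remaining case $j=2$ would imply the lower bound in Corollary \ref{cor:lattice} up to a constant (Remark \ref{rem:Bertrand}). Conversely, we deduce the case $j=2$ for two units which generate linearly disjoint fields (Corollary \ref{cor:Bertrand}). We do not prove the case $j=2$ in general.

\subsection{The Archimedean local inequality}

The arithmetic framework of our proof is due to Dimitrov \cite{Dim}. From two monic polynomials congruent modulo $4$, he extracts a square root with integral Taylor coefficients. This function is holomorphic off a \emph{hedgehog}
\[
E(a_1,\dots,a_n)\coloneqq\bigcup_{j=1}^n[0,a_j]\subseteq\C ,
\]
where the $a_j$ are the roots of the two polynomials. By P\'olya's theorem it is rational if the hedgehog has capacity less than $1$. Dimitrov then applies Dubinin's inequality \cite{Dub}
\begin{equation}\label{eq:Dubinin}
\log\capa E(a_1,\dots,a_n)\le\max_j\log|a_j|-\frac{\log4}{n}.
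\end{equation}
This inequality treats every segment as if it were the longest. We replace it by the following.

\begin{theorem*}
For any $n\ge1$ and any $a_1,\dots,a_n\in\C^\times$, we have
\begin{equation}\label{eq:localintro}
\log\capa E(a_1,\dots,a_n)\le\frac12\sum_{j=1}^n(\log^+|a_j|)^2-\frac{\kappa}{2n}.
\end{equation}
\end{theorem*}

This is Theorem \ref{thm:local} below. Its proof does not use \eqref{eq:Dubinin}. Instead we estimate, in two ways, the energy distance between the equilibrium measure of the hedgehog and the uniform measure on the unit circle. The distance is at least $\sqrt{\kappa/n}$, because the first measure lives on $n$ rays. If the capacity is at least $1$, then the distance is at most the $\ell^2$ norm of the vector $(\log^+|a_j|)_j$.

Section \ref{sec:potential} contains this argument. In Section \ref{sec:congruent} we sum the local inequality over the Archimedean places of a number field. In Section \ref{sec:main} we prove Theorem \ref{thm:intro} by descent through cyclotomic fields, and then derive its consequences.

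\section{Logarithmic potentials}\label{sec:potential}

\subsection{Setup}

For compactly supported signed measures on $\C$ of finite logarithmic energy, write
\[
I(\nu,\nu')\coloneqq\iint\log\frac1{|z-w|}\,d\nu(z)\,d\nu'(w),\qquad I(\nu)\coloneqq I(\nu,\nu).
\]
A compact set $E\subseteq\C$ of positive capacity carries an equilibrium probability measure $\mu$, with $I(\mu)=-\log\capa E$. Let $\sigma$ be the uniform probability measure on the unit circle. Jensen's formula gives
\begin{equation}\label{eq:Jensen}
I(\sigma)=0,\qquad I(\mu,\sigma)=-\int\log^+|z|\,d\mu .
\end{equation}

We normalize the Dirichlet integral by
\[
\DD(\varphi)\coloneqq\frac1{2\pi}\int_\C|\nabla\varphi|^2 .
\]
It is conformally invariant, so it may be computed in the coordinates $s+i\theta=\log z$. A function $\varphi\colon\C\to\R$ is \emph{admissible} if it is bounded and continuous, is locally Lipschitz outside a finite set, and has $\DD(\varphi)<\infty$. Admissible functions lie in $W^{1,2}_{\mathrm{loc}}(\C)$, being absolutely continuous along almost every horizontal and vertical segment.

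The next lemma is standard. For its use in the theory of heights, see Favre and Rivera-Letelier \cite{FRL}.

\begin{lemma}\label{lem:duality}
Let $\mu$ be a compactly supported probability measure of finite energy. Then $I(\mu-\sigma)\ge0$, and every admissible $\varphi$ satisfies
\begin{equation}\label{eq:duality}
\Bigl|\int\varphi\,d\mu-\int\varphi\,d\sigma\Bigr|^2\le I(\mu-\sigma)\,\DD(\varphi).
\end{equation}
\end{lemma}

\begin{proof}
Put $\nu=\mu-\sigma$ and $U(z)=-\int\log|z-w|\,d\nu(w)$. Since $\nu$ has total mass zero, we have $\nabla U\in L^2(\C)$ and $I(\nu)=\DD(U)$ \cite[Chapter I, \S4]{Landkof}. For smooth compactly supported $\varphi$, integration by parts gives
\[
\int\varphi\,d\nu=\frac1{2\pi}\int\nabla\varphi\cdot\nabla U,
\]
and \eqref{eq:duality} follows from Cauchy--Schwarz. Mollification extends it to compactly supported admissible functions.

For the general case, take $R>1$. Let $\chi_R$ equal $1$ on $|z|\le R$, equal $2-\log|z|/\log R$ on $R\le|z|\le R^2$, and vanish elsewhere. Then $\DD(\chi_R)=1/\log R$, so
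\[
\DD(\chi_R\varphi)^{1/2}\le\DD(\varphi)^{1/2}+\|\varphi\|_\infty(\log R)^{-1/2}.
\]
Apply \eqref{eq:duality} to $\chi_R\varphi$ and let $R\to\infty$.
\end{proof}

\subsection{Energy estimate: directions}

\begin{lemma}\label{lem:rays}
Let $\mu$ be a compactly supported probability measure of finite energy, carried by a union of at most $n$ rays from the origin. Then
\[
I(\mu-\sigma)\ge\frac\kappa n .
\]
\end{lemma}

\begin{proof}
The rays cut the plane into sectors of angles $\ell_1,\dots,\ell_k>0$, where $k\le n$ and $\sum_j\ell_j=2\pi$. Hence
\begin{equation}\label{eq:S}
S\coloneqq\sum_{j=1}^k\ell_j^2\ge\frac{4\pi^2}{n}.
\end{equation}
Fix a nonempty finite set $J$ of odd positive integers, and put $\tau=\sum_{r\in J}r^{-3}$. In a sector of angle $\ell$, let $s=\log|z|$ and let $\theta\in[0,\ell]$ be the angle measured from the initial ray. On this sector, define
\[
\varphi(z)\coloneqq\ell\sum_{r\in J}\frac1{r^2}\,e^{-r\pi|s|/\ell}\sin\frac{r\pi\theta}{\ell}.
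\]
With $\varphi(0)=0$, this defines an admissible function which vanishes on all of the rays. Thus $\int\varphi\,d\mu=0$. On the other hand,
\[
\int\varphi\,d\sigma=\frac1{2\pi}\sum_{j=1}^k\sum_{r\in J}\frac{\ell_j}{r^2}\cdot\frac{2\ell_j}{r\pi}=\frac{\tau S}{\pi^2}.
\]

On the strip $\R\times[0,\ell]$, the gradients of the functions $e^{-r\pi|s|/\ell}\sin(r\pi\theta/\ell)$ are mutually orthogonal in $L^2$. The $r$-th has squared norm
\[
\int_0^\ell\int_\R\Bigl(\frac{r\pi}\ell\Bigr)^2e^{-2r\pi|s|/\ell}\,ds\,d\theta=r\pi .
\]
Therefore
\[
\DD(\varphi)=\frac1{2\pi}\sum_{j=1}^k\sum_{r\in J}\frac{\ell_j^2}{r^4}\cdot r\pi=\frac{\tau S}2 .
\]
Lemma \ref{lem:duality} and \eqref{eq:S} now give
\[
I(\mu-\sigma)\ge\frac{2\tau S}{\pi^4}\ge\frac{8\tau}{\pi^2n}.
\]
As $J$ exhausts the odd positive integers, $8\tau$ tends to $7\zeta(3)$.
\end{proof}

\subsection{Energy estimate: lengths}

\begin{lemma}\label{lem:spike}
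Let $a\in\C^\times$ and $x=\log^+|a|$. There is an admissible function $\psi_a$ such that
\begin{enumerate}
\item $0\le\psi_a(z)\le\log^+|z|$ for all $z\in\C$;
\item $\psi_a(z)=\log^+|z|$ for $z\in[0,a]$;
\item $\DD(\psi_a)\le x^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x=0$, take $\psi_a=0$. Otherwise, after a rotation, we may assume $a=e^x>1$. The Joukowski map
\[
u\longmapsto w=\frac12\Bigl(u+\frac{x^2}u\Bigr)
\]
is a conformal bijection from $\{0<|u|<x\}$ onto $\C\setminus[-x,x]$. Write $u(w)=w-\sqrt{w^2-x^2}$ for its inverse. We have
\begin{equation}\label{eq:Jouk}
\re w=\frac12\Bigl(1+\frac{x^2}{|u|^2}\Bigr)\re u .
\end{equation}
Hence $u$ maps the slit half-plane $\{\re w>0\}\setminus(0,x]$ onto the half-disc $\{|u|<x,\ \re u>0\}$.

The function $\Psi\coloneqq\re u$ extends continuously to $\{\re w\ge0\}$, and is locally Lipschitz away from $w=x$. By \eqref{eq:Jouk} we have $0\le\Psi(w)\le\min(\re w,x)$, and $\Psi(w)=w$ for $w\in[0,x]$. We also have $\Psi(\overline w)=\Psi(w)$. Since $|\nabla\Psi|^2=|u'|^2$ is the Jacobian of $u$, its integral is the area of the half-disc:
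\begin{equation}\label{eq:area}
\int_{\re w>0}|\nabla\Psi|^2=\frac{\pi x^2}2 .
\end{equation}

Set $\psi_a(z)=0$ for $|z|\le1$, and $\psi_a(e^{s+i\theta})=\Psi(s+i\theta)$ for $s\ge0$ and $|\theta|\le\pi$. The two definitions agree on the unit circle, and the values at $\theta=\pm\pi$ agree by symmetry. Properties (1) and (2) follow from those of $\Psi$. Property (3) follows from \eqref{eq:area}, since $\DD(\psi_a)$ involves only the part of the half-plane with $|\theta|\le\pi$.
\end{proof}

\begin{lemma}\label{lem:lengths}
Let $\mu$ be a probability measure of finite energy on $E(a_1,\dots,a_n)$. Then
\[
2\int\log^+|z|\,d\mu\le I(\mu-\sigma)^{1/2}\Bigl(\sum_{j=1}^n(\log^+|a_j|)^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\psi=\max_j\psi_{a_j}$. Then $\psi=\log^+|z|$ on the hedgehog, and $\psi=0$ on the unit circle. At almost every point, $\nabla\psi$ equals one of the $\nabla\psi_{a_j}$. So $\psi$ is admissible, with
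\[
\DD(\psi)\le\sum_j\DD(\psi_{a_j})\le\frac14\sum_j(\log^+|a_j|)^2 .
\]
Apply Lemma \ref{lem:duality} to $\psi$.
\end{proof}

\subsection{Capacity of hedgehogs}

\begin{theorem}\label{thm:local}
For any $n\ge1$ and any $a_1,\dots,a_n\in\C^\times$, not necessarily distinct, we have
\[
\log\capa E(a_1,\dots,a_n)\le\frac12\sum_{j=1}^n(\log^+|a_j|)^2-\frac{\kappa}{2n}.
\]
\end{theorem}

\begin{proof}
The set $E=E(a_1,\dots,a_n)$ contains a segment, so it has positive capacity. Let $\mu$ be its equilibrium measure, and put
\[
\delta=I(\mu-\sigma)^{1/2},\qquad X=\Bigl(\sum_j(\log^+|a_j|)^2\Bigr)^{1/2}.
\]
By \eqref{eq:Jensen}, we have $\delta^2=-\log\capa E+2\int\log^+|z|\,d\mu$. Lemmas \ref{lem:lengths} and \ref{lem:rays} give
\[
\log\capa E\le\delta X-\delta^2\le\frac{X^2}2-\frac{\delta^2}2\le\frac{X^2}2-\frac\kappa{2n}.\qedhere
\]
\end{proof}

\begin{remark}
The theorem shows that a hedgehog of capacity at least $1$ has $\sum_j(\log^+|a_j|)^2\ge\kappa/n$. The regular hedgehog $\{z:z^n\in[0,4]\}$ has capacity $1$, and for it the sum equals $(\log4)^2/n$. So the constant $\kappa$ is within a factor $2.3$ of the best possible.
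\end{remark}

\begin{remark}\label{rem:p<2}
No such statement holds with an exponent $p<2$. Take $n$ equally spaced segments of length $1$, and extend one of them to length $e^x$, where $x=3/\sqrt n$. Call the result $E$, and let $B$ be the closed unit disc. Then $\capa(E\cap B)=4^{-1/n}$ and $\capa(E\cup B)=\cosh^2(x/2)$. Renggli's inequality \cite{Renggli}
\[
\capa(E\cup B)\capa(E\cap B)\le\capa(E)\capa(B)
\]
shows that $\capa E>1$ for large $n$. But the $L^p$ mean of the $\log^+|a_j|$ is $3n^{-1/2-1/p}$, which is $o(1/n)$ for $p<2$.
\end{remark}

\section{Congruent polynomials}\label{sec:congruent}

The congruences and the square root used in this section come from \cite{Dim}. We include proofs in the form that we need.

\subsection{Additional notation}

Let $K$ be a number field, and let $P=\prod_{i=1}^D(X-\beta_i)\in\OO_K[X]$ be monic. For $k\ge1$, set
\[
P_k(X)\coloneqq\prod_{i=1}^D(X-\beta_i^k)\in\OO_K[X],\qquad P^*(T)\coloneqq\prod_{i=1}^D(1-\beta_iT)\in\OO_K[T].
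\]
We have $(P_2)_2=P_4$ and
\begin{equation}\label{eq:Graeffe}
P_2^*(T^2)=P^*(T)P^*(-T).
\end{equation}
Congruences between polynomials are taken coefficientwise in $\OO_K$. Counting roots with multiplicity, define
\begin{equation}
Q(P)\coloneqq\frac1{[K:\Q]}\sum_{\iota\colon K\to\C}\ \sum_{(\iota P)(a)=0}(\log^+|a|)^2 .
\end{equation}
For any automorphism $g$ of $K$, we have
\begin{equation}\label{eq:Qrules}
Q(gP)=Q(P),\qquad Q(P_k)=k^2Q(P).
\end{equation}

For a nonzero algebraic integer $\alpha$, the number $h_2(\alpha)^2$ is the average of $(\log^+|\iota\alpha|)^2$ over the complex embeddings $\iota$ of any number field containing $\alpha$. Thus $h_2(\alpha^k)=kh_2(\alpha)$, and $h_2(\omega\alpha)=h_2(\alpha)$ for every root of unity $\omega$. If $P$ is the minimal polynomial of $\alpha$ over $K$, of degree $D$, then
\begin{equation}\label{eq:Qh}
Q(P)=D\,h_2(\alpha)^2 .
\end{equation}

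\subsection{Congruences modulo \texorpdfstring{$4$}{4}}

\begin{lemma}\label{lem:lift}
Let $P,R\in\OO_K[X]$ be monic of the same degree. If $P\equiv R\pmod2$, then $P_2\equiv R_2\pmod4$.
\end{lemma}

\begin{proof}
Write $R^*=P^*+2V$ with $V\in\OO_K[T]$, and put $W(T)=V(T)P^*(-T)$. By \eqref{eq:Graeffe},
\[
R_2^*(T^2)-P_2^*(T^2)=2\bigl(W(T)+W(-T)\bigr)+4V(T)V(-T).
\]
Every coefficient of $W(T)+W(-T)$ is divisible by $2$.
\end{proof}

\begin{lemma}\label{lem:cyclotomic}
Let $\omega$ be a primitive $m$-th root of unity, let $K=\Q(\omega)$, and let $P\in\OO_K[X]$ be monic.
\begin{enumerate}
\item Suppose $m$ is odd, and let $g$ be the automorphism of $K$ with $g\omega=\omega^2$. Then $gP_2\equiv P_4\pmod4$.
\item Suppose $4\mid m$, and let $g$ be the automorphism of $K$ with $g\omega=-\omega$. Then $gP_2\equiv P_2\pmod4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\OO_K=\Z[\omega]$. In case (1), we have $gc\equiv c^2\pmod2$ for all $c\in\OO_K$. Hence
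\[
P_2^*(T^2)\equiv P^*(T)^2\equiv(gP)^*(T^2)\pmod 2,
\]
that is, $gP\equiv P_2\pmod2$. In case (2), we have $gc\equiv c\pmod2$ for all $c\in\OO_K$, so $gP\equiv P\pmod2$. In both cases, apply Lemma \ref{lem:lift}.
\end{proof}

\subsection{Rationality}

For a power series $f=\sum_{k\ge0}f_kT^k$ over a field, put
\[
H_N(f)\coloneqq\det(f_{i+j+1})_{0\le i,j<N}.
\]
We use two classical facts.
\begin{itemize}
\item \emph{Kronecker's criterion.} If $H_N(f)=0$ for all large $N$, then $f$ is a rational function.
\item \emph{P\'olya's inequality} \cite{Polya}. Let $E\subseteq\C$ be compact with connected complement, and let $f\in\C[[T]]$. Suppose that $f(1/z)$ converges near $\infty$ and extends holomorphically to $\mathbb P^1(\C)\setminus E$. Then
\[
\limsup_{N\to\infty}|H_N(f)|^{1/N^2}\le\capa E .
\]
\end{itemize}

\begin{proposition}\label{prop:gap}
Let $K$ be a number field. Let $A,B\in\OO_K[X]$ be monic of degree $D\ge1$, with nonzero constant terms, and assume that $A$ has simple roots. If $A\equiv B\pmod4$ and
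\begin{equation}\label{eq:small}
Q(A)+Q(B)<\frac\kappa{2D},
\end{equation}
then $A=B$.
\end{proposition}

\begin{proof}
Since $A^*(0)=B^*(0)=1$, the congruence gives $B^*/A^*=1+4u$ with $u\in T\OO_K[[T]]$. The series
\[
\sqrt{1+4u}=1+2\sum_{k\ge1}\frac{(-1)^{k-1}}{k}\binom{2k-2}{k-1}u^k
\]
has integer coefficients, since the Catalan numbers are integers. Therefore
\[
f\coloneqq\sqrt{B^*/A^*}\in1+T\OO_K[[T]].
\]

Fix an embedding $\iota\colon K\to\C$. Let $a_1,\dots,a_D$ and $b_1,\dots,b_D$ be the roots of $\iota A$ and $\iota B$, and let $E_\iota$ be the hedgehog on these $2D$ points. For $a\neq0$, the principal branch of $(1-a/z)^{1/2}$ is holomorphic and nonvanishing on $\mathbb P^1(\C)\setminus[0,a]$. So
\[
(\iota f)(1/z)=\prod_{i=1}^D(1-b_i/z)^{1/2}(1-a_i/z)^{-1/2}
\]
extends holomorphically to $\mathbb P^1(\C)\setminus E_\iota$. Averaging Theorem \ref{thm:local} over $\iota$ and using \eqref{eq:small}, we find
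\[
\frac1{[K:\Q]}\sum_\iota\log\capa E_\iota\le\frac{Q(A)+Q(B)}2-\frac\kappa{4D}<0 .
\]
P\'olya's inequality then gives
\[
\limsup_{N\to\infty}\bigl|\mathrm N_{K/\Q}H_N(f)\bigr|^{1/N^2}\le\prod_\iota\capa E_\iota<1 .
\]
These norms are rational integers, so $H_N(f)=0$ for all large $N$. Thus $f$ is rational.

It follows that $B^*/A^*$ has even order at every point. Each root of $A$ is simple, so it must also be a root of $B$. As $A$ and $B$ are monic of the same degree, they are equal.
\end{proof}

\section{Main theorem}\label{sec:main}

\subsection{Statement of main theorem}

Write $K_m$ for the $m$-th cyclotomic field.

\begin{theorem}\label{thm:main}
Let $\alpha$ be a nonzero algebraic integer which is not a root of unity. For every $m\ge1$, we have
\begin{equation}\label{eq:main}
[K_m(\alpha):K_m]^2\,h_2(\alpha)^2\ge c_0 .
\end{equation}
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:main} implies Theorem \ref{thm:intro}]
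By the Kronecker--Weber theorem, the minimal polynomial of $\alpha$ over $\Q^{\ab}$ has coefficients in some $K_m$. For this $m$, we have $[K_m(\alpha):K_m]=D(\alpha)$.
\end{proof}

We prove Theorem \ref{thm:main} by descent. We use a Frobenius element when $2$ is unramified and an inertia element when $2$ is ramified. This device goes back to Amoroso and Dvornicich \cite{ADv}; see also \cite{AZ,Dim}.

Suppose that \eqref{eq:main} fails for some pair $(\alpha,m)$. Among all such pairs, choose one with $D\coloneqq[K_m(\alpha):K_m]$ minimal, and subject to this, with $m$ minimal. Put $K=K_m$, and let $P\in\OO_K[X]$ be the minimal polynomial of $\alpha$ over $K$. By \eqref{eq:Qh} and Kronecker's theorem,
\begin{equation}\label{eq:counter}
0<Q(P)<\frac{\kappa}{40D}.
\end{equation}

\begin{lemma}\label{lem:square}
We have $K(\alpha^2)=K(\alpha)$. In particular $P_2$ is the minimal polynomial of $\alpha^2$ over $K$, and it has simple roots.
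\end{lemma}

\begin{proof}
Otherwise $\alpha^2$ has degree $D/2$ over $K$. Since $h_2(\alpha^2)=2h_2(\alpha)$, the pair $(\alpha^2,m)$ also violates \eqref{eq:main}. This contradicts the minimality of $D$.
\end{proof}

If $m\equiv2\pmod4$, then $K_m=K_{m/2}$, contrary to the minimality of $m$. The two remaining cases are excluded in Sections \ref{ssec:odd} and \ref{ssec:even}.

\subsection{Descent: odd conductor}\label{ssec:odd}

\begin{proof}[Proof of Theorem \ref{thm:main} when the minimal pair has $m$ odd]
Take $g$ as in Lemma \ref{lem:cyclotomic}(1), and set $A=gP_2$ and $B=P_4$. Then $A\equiv B\pmod4$, and $A$ has simple roots by Lemma \ref{lem:square}. By \eqref{eq:Qrules} and \eqref{eq:counter},
\[
Q(A)+Q(B)=20\,Q(P)<\frac\kappa{2D}.
\]
Proposition \ref{prop:gap} gives $A=B$. Applying $Q$ yields $4Q(P)=16Q(P)$, which contradicts $Q(P)>0$.
\end{proof}

\subsection{Descent: even conductor}\label{ssec:even}

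\begin{proof}[Proof of Theorem \ref{thm:main} when the minimal pair has $4\mid m$]
Take $\omega$ and $g$ as in Lemma \ref{lem:cyclotomic}(2). The fixed field of $g$ is $K'=\Q(\omega^2)=K_{m/2}$, and $[K:K']=2$. Set $A=P_2$ and $B=gP_2$. Then $A\equiv B\pmod4$, the roots of $A$ are simple, and
\[
Q(A)+Q(B)=8\,Q(P)<\frac\kappa{2D}.
\]
Proposition \ref{prop:gap} gives $gP_2=P_2$, so $P_2\in K'[X]$.

Since $P_2$ is irreducible over $K$, the field $L'=K'(\alpha^2)$ has degree $D$ over $K'$. By Lemma \ref{lem:square}, the field $L=K(\alpha)$ equals $L'(\omega)$. It has degree $2D$ over $K'$, so $[L:L']=2$.

The nontrivial automorphism of $L/L'$ sends $\omega$ to $-\omega$, and sends $\alpha$ to $\pm\alpha$. It therefore fixes one of $\alpha$ and $\omega\alpha$. Call this element $\beta$. It is a nonzero algebraic integer in $L'$ and is not a root of unity. Moreover
\[
h_2(\beta)=h_2(\alpha),\qquad[K'(\beta):K']\le D .
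\]
So $(\beta,m/2)$ violates \eqref{eq:main}, contrary to the choice of $(\alpha,m)$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{Consequences: algebraic integers}

\begin{corollary}\label{cor:Mahler}
Let $\alpha$ be a nonzero algebraic integer of degree $d$ which is not a root of unity.
\begin{enumerate}
\item We have $h_\infty(\alpha)\log M(\alpha)\ge c_0/d$. In particular, if all conjugates of $\alpha$ have modulus at most $e^{C/d}$, then $\log M(\alpha)\ge c_0/C$.
\item If $k$ conjugates of $\alpha$ lie outside the closed unit disc, then $h_\infty(\alpha)\ge\sqrt{c_0/(kd)}$.
\item We have $\sum_{i=1}^d|\alpha_i|^2\ge d+2c_0/d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $x_i=\log^+|\alpha_i|$. Theorem \ref{thm:intro} gives $\sum_ix_i^2\ge c_0/d$. This sum is at most $h_\infty(\alpha)\sum_ix_i$, and also at most $kh_\infty(\alpha)^2$. This proves (1) and (2). For (3), sum the inequalities
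\[
|\alpha_i|^2\ge1+2\log|\alpha_i|+2x_i^2
\]
and use $\sum_i\log|\alpha_i|\ge0$.
\end{proof}

Since the constant in Theorem \ref{thm:main} is independent of $m$, we can pass to a limit over roots of unity. This gives a version in several variables which depends on only one of the partial degrees.

\begin{corollary}
Let $F\in\Z[y_1^{\pm1},\dots,y_k^{\pm1}][X]$ be monic of degree $D$ in $X$. Assume that its zero locus in $\G_m^{k+1}$ is not a finite union of torsion cosets. Then
\[
\int_{(S^1)^k}\ \sum_{F(a,y)=0}(\log^+|a|)^2\,dy\ge\frac{c_0}D,
\]
where $dy$ is the Haar probability measure and roots are counted with multiplicity.
\end{corollary}

\begin{proof}
Let $Y$ be an irreducible component of the zero locus over $\overline\Q$ which is not a torsion coset. It is defined by a monic irreducible factor $G(X,y)$ of $F$, with $G(0,y)$ not identically zero. By Laurent's theorem \cite{Laurent}, the torsion points of $Y$ are not Zariski dense in $Y$. Since $\dim Y=k$, their projections to $\G_m^k$ lie in a hypersurface $Z$. Enlarge $Z$ so that it is defined over $\Q$ and contains the zeros of $G(0,y)$.

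Write $\Phi(y)$ for the integrand, which is continuous and nonnegative. Let $y\notin Z$ be a torsion point, and let $\alpha$ be a root of $G(X,y)$. Then $\alpha$ is a nonzero algebraic integer and is not a root of unity. Its degree $D'$ over the cyclotomic field $\Q(y)$ is at most $D$. By \eqref{eq:Qh} and Theorem \ref{thm:main}, the average of $\Phi$ over the Galois orbit of $y$ is at least
\[
D'h_2(\alpha)^2\ge c_0/D'\ge c_0/D .
\]

Only $O(N^{k-1})$ of the $N^k$ points of order dividing $N$ lie on $Z$. So the average of $\Phi$ over all of these points is at least $(1-O(1/N))c_0/D$. These averages are Riemann sums for the integral, and we let $N\to\infty$.
\end{proof}

\subsection{Consequences: unit lattices}

Let $L$ be a number field of degree $n$. For $\varepsilon\in\OO_L^\times$, put
\[
l(\varepsilon)\coloneqq(\log|\iota\varepsilon|)_{\iota\colon L\to\C}\in\R^n .
\]
Comparing the contributions of each complex place gives
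\begin{equation}\label{eq:compare}
\|l(\varepsilon)\|^2\le\|\LOG(\varepsilon)\|^2\le2\|l(\varepsilon)\|^2 .
\end{equation}
The same inequalities hold for the associated quadratic forms on $\OO_L^\times\otimes\R$. If $\varepsilon$ is not a root of unity, we apply Theorem \ref{thm:intro} to $\varepsilon$ and to $\varepsilon^{-1}$, and obtain
\begin{equation}\label{eq:unitbound}
\|l(\varepsilon)\|^2=n\bigl(h_2(\varepsilon)^2+h_2(\varepsilon^{-1})^2\bigr)\ge\frac{2c_0n}{D(\varepsilon)^2}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
The lower bound follows from \eqref{eq:compare} and \eqref{eq:unitbound}, since $D(\varepsilon)\le n$ and $2c_0>1/25$.

For the upper bound, write $n=2k$ and $\gamma=(1+\sqrt5)/2$. The number $\gamma$ is a fundamental unit of $\Q(\sqrt5)$. In that field it is not a $p$-th power for any prime $p$, and it is not $-4$ times a fourth power. By Capelli's criterion, $X^k-\gamma$ is irreducible over $\Q(\sqrt5)$. So the unit $\varepsilon=\gamma^{1/k}$ generates a field of degree $n$. Every coordinate of $l(\varepsilon)$ equals $\pm(\log\gamma)/k$, whence
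\[
\|\LOG(\varepsilon)\|^2\le\frac{8(\log\gamma)^2}n<\frac{49}{25n}.\qedhere
\]
\end{proof}

For the same unit, the sum in Corollary \ref{cor:Mahler}(3) equals $n\cosh(4n^{-1}\log\gamma)=n+O(1/n)$. So the order of the gap there is also optimal.

\begin{corollary}\label{cor:Bertrand}
Let $\varepsilon,\eta\in\OO_L^\times$ be units of infinite order such that $\Q(\varepsilon)$ and $\Q(\eta)$ are linearly disjoint over $\Q$. Then
\[
\|\LOG(\varepsilon)\wedge\LOG(\eta)\|\ge2c_0>\frac1{24}.
\]
\end{corollary}

\begin{proof}
Let $d$ and $d'$ be the degrees of $\varepsilon$ and $\eta$, so that $dd'\le n$. As $\iota$ runs over the embeddings of $L$, the pair $(\iota\varepsilon,\iota\eta)$ runs equally often over all pairs of conjugates. The logarithms of the absolute values of the conjugates of a unit sum to zero, so $l(\varepsilon)$ and $l(\eta)$ are orthogonal. By \eqref{eq:unitbound},
\[
\|l(\varepsilon)\wedge l(\eta)\|=\|l(\varepsilon)\|\,\|l(\eta)\|\ge\frac{2c_0n}{dd'}\ge2c_0 .
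\]
By \eqref{eq:compare}, passing from $l$ to $\LOG$ does not decrease Gram determinants.
\end{proof}

\begin{remark}\label{rem:Bertrand}
Suppose Bertrand's question has a positive answer for $j=2$, with constant $c>0$. Let $\varepsilon$ be a unit of infinite order and degree $d$, and put $t^2=h_2(\varepsilon)^2+h_2(\varepsilon^{-1})^2$ with $t>0$. At least one of $(1+\sqrt5)/2$ and $1+\sqrt2$ is multiplicatively independent of $\varepsilon$. Call it $\eta$. In the field $\Q(\varepsilon,\eta)$, which has degree at most $2d$, we get
\[
c\le\|\LOG(\varepsilon)\|\,\|\LOG(\eta)\|\le4d\,t\log(1+\sqrt2).
\]
Thus $t\gg1/d$. So any positive answer for $j=2$ must contain the lower bound of Corollary \ref{cor:lattice}, up to the constant.
\end{remark}

\begin{thebibliography}{CFS19}

\bibitem[AV20]{AV}
S.~Akhtari and J.~D.~Vaaler, \emph{A bound for the exterior product of $S$-units}, arXiv:2009.10857.

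\bibitem[AD99]{AD}
F.~Amoroso and S.~David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. reine angew. Math. \textbf{513} (1999), 145--179.

\bibitem[AD21]{AD21}
F.~Amoroso and S.~David, \emph{Covolumes, unit\'es, r\'egulateur: conjectures de D.~Bertrand et F.~Rodriguez-Villegas}, Ann. Math. Qu\'ebec \textbf{45} (2021), 1--18.

\bibitem[ADv00]{ADv}
F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem[AZ00]{AZ}
F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

\bibitem[Ber97]{Ber}
D.~Bertrand, \emph{Duality on tori and multiplicative dependence relations}, J. Austral. Math. Soc. Ser. A \textbf{62} (1997), 198--216.

\bibitem[CFS19]{CFS}
T.~Chinburg, E.~Friedman and J.~Sundstrom, \emph{A case of the Rodriguez Villegas conjecture}, with an appendix by F.~Rodriguez Villegas, arXiv:1903.01384.

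\bibitem[Dim19]{Dim}
V.~Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.

\bibitem[Dob79]{Dob}
E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[Dub84]{Dub}
V.~N.~Dubinin, \emph{On the change in harmonic measure under symmetrization}, Mat. Sb. \textbf{124(166)} (1984), 272--279.

\bibitem[FRL06]{FRL}
C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[Kes91]{Kessler}
V.~Kessler, \emph{On the minimum of the unit lattice}, S\'em. Th\'eor. Nombres Bordeaux (2) \textbf{3} (1991), 377--380.

\bibitem[Lan72]{Landkof}
N.~S.~Landkof, \emph{Foundations of Modern Potential Theory}, Grundlehren Math. Wiss. 180, Springer, 1972.

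\bibitem[Lau84]{Laurent}
M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

\bibitem[Leh33]{Lehmer}
D.~H.~Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. (2) \textbf{34} (1933), 461--479.

\bibitem[P\'ol28]{Polya}
G.~P\'olya, \emph{\"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe}, Math. Ann. \textbf{99} (1928), 687--706.

\bibitem[Ren61]{Renggli}
H.~Renggli, \emph{An inequality for logarithmic capacities}, Pacific J. Math. \textbf{11} (1961), 313--314.

\bibitem[SZ65]{SZ}
A.~Schinzel and H.~Zassenhaus, \emph{A refinement of two theorems of Kronecker}, Michigan Math. J. \textbf{12} (1965), 81--85.

\bibitem[Sie69]{Siegel}
C.~L.~Siegel, \emph{Absch\"atzung von Einheiten}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1969), 71--86.

\end{thebibliography}

\end{document}
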